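\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fl}{\mathfrak l}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Entropy in the thin part for arbitrary discrete subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

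\begin{abstract}
For a diagonalizable element of a semisimple Lie group $G$, we bound the entropy of an invariant measure on $G/\Gamma$ in terms of the mass of the thin part, uniformly over all discrete subgroups $\Gamma$. The constant is explicit, and it is optimal when $G$ is quasi-split. In particular, no discrete subgroup of $\SL_n(\R)$ carries more entropy in its thin part than $\SL_n(\Z)$ carries in its cusp. The same constant bounds the dimension of divergent trajectories on the space of lattices in any representation of $G$.
\end{abstract}
\maketitle

\section{Introduction}

Let $H=\diag(H_1,\dots,H_n)$ be real of trace zero, and let $T$ be the translation by $\exp H$ on $\SL_n(\R)/\SL_n(\Z)$. Its maximal entropy is $h=\sum_{i<j}|H_i-H_j|$. Measures that leave through the cusp stay a definite amount below this value.

\begin{thm}[Mor \cite{Mo2}]\label{thm:mor}
If $T$-invariant probability measures $\mu_i$ tend to zero in the weak$^*$ topology, then $\limsup h_{\mu_i}(T)\le h-\sum_j\max(H_j,0)$.
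\end{thm}

The case $n=2$ is in \cite{ELMV}, and the case $H=\diag(\frac12,\frac12,-1)$ is due to Einsiedler and Kadyrov \cite{EK}. For $H=\diag(\frac1d,\dots,\frac1d,-1)$, Kadyrov \cite{Ka} constructed escaping measures with entropy tending to $d$ and conjectured the matching inequality between entropy and mass. That was proved in \cite{KKLM}, for all $H$ with two eigenvalues. There are analogues for lattices in rank one \cite{EKP} and for geometrically finite manifolds \cite{RV}. Each of these results rests on a description of the cusps of the given quotient. We show that such an inequality is a property of the ambient group. It holds for all discrete subgroups at once, and we determine its constant.

Throughout, $G$ is a connected semisimple real Lie group with finite center and no compact factors. We fix $H\in\g$ such that $\ad H$ is diagonalizable over $\R$ and $H$ has nonzero projection to every simple factor. Put $a_t=\exp(tH)$. Let $\fu$ be the sum of the positive eigenspaces of $\ad H$, let $U=\exp\fu$, and let $h=\tr(\ad H|\fu)$.

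Let $\Gamma$ be a discrete subgroup of $G$, possibly with torsion and of infinite covolume. On $X=G/\Gamma$ put $T(x)=a_1x$. Fix a Euclidean norm on $\g$ and define
\[
\hgt(x)=\sup\{\|Y\|^{-1}: 0\ne Y\in\g,\ \exp(Y)x=x\},\qquad X_{\ge M}=\{x:\hgt(x)\ge M\},
\]
with $\sup\emptyset=0$. Thus $X_{\ge M}$ is the thin part of $X$. If $\Gamma$ is a lattice, its complement is relatively compact.

The constant comes from the root system of $\g_\C$. Choose a Cartan subalgebra of $\g_\C$ containing $H$, and positive roots for which $H$ is dominant. Let $\ft$ be the real span of the coroots and $W$ the Weyl group. Let $\alpha_k$ be the simple roots, $\omega_k$ the fundamental weights, and $\rho=\sum\omega_k$. Complex conjugation of representations of $\g$ acts on highest weights by a diagram automorphism of order at most two, which we denote by a bar. It is trivial if $G$ is split. Put
\[
\fa=\{\xi\in\ft:\bar\xi=\xi\},\qquad \Pi=\conv(WH)\cap\fa,\qquad \ell(\nu)=\rho(H-\nu),
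\]
and
\begin{equation}\label{eq:kappa}
\kappa=\min\{\ell(\nu):\ \nu\in\Pi,\ \omega_k(\nu)\le0\text{ for some }k\}.
\end{equation}
We have $\kappa>0$, and $\kappa=\sum_j\max(H_j,0)$ for $G=\SL_n(\R)$; see \S\ref{sec:kappa}.

\begin{thm}\label{thm:entropy}
For every $\epsilon>0$ there is $M$ such that, for every discrete subgroup $\Gamma$ of $G$ and every $T$-invariant probability measure $\mu$ on $X=G/\Gamma$,
\[
h_\mu(T)\le h-\kappa\,\mu(X_{\ge M})+\epsilon .
\]
\end{thm}

\begin{thm}\label{thm:sharp}
Suppose that $G$ is quasi-split, for example split or complex. There is a lattice $\Gamma$ such that, for all $\epsilon>0$ and $M$, some $T$-invariant probability measure $\mu$ on $G/\Gamma$ has $h_\mu(T)>h-\kappa-\epsilon$ and $\mu(X_{\ge M})>1-\epsilon$. For $G=\SL_n(\R)$ one can take $\Gamma=\SL_n(\Z)$.
\end{thm}

So for quasi-split $G$, the largest entropy that the thin part of any quotient can carry is exactly $h-\kappa$. For $\SL_n(\Z)$, Theorem~\ref{thm:sharp} is proved in \cite{Ka} for the flow considered there and is announced in \cite{Mo2} for all flows.

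We do not determine the optimal constant when $G$ is not quasi-split. It cannot be read off from the cusps. In $\SO(n,1)^\circ$, with $h=n-1$, cusps of lattices carry entropy $h/2$. But a rotation of large order, together with a lattice in a copy of $\SO(n-2,1)^\circ$ commuting with it, gives a measure of entropy $h-2$ in the thin part.

Since $M$ does not depend on $\Gamma$, the conjecture of \cite{Ka} extends to varying quotients. A measure on $G/\Gamma$ defines a random subgroup of $G$, namely the stabilizer of a random point. Its law is a measure on the compact Chabauty space of closed subgroups.

\begin{cor}\label{cor:chab}
Let $\Gamma_i$ be discrete subgroups of $G$, and let $\mu_i$ be $T$-invariant probability measures on $G/\Gamma_i$ with $\liminf h_{\mu_i}(T)\ge h-c\kappa$. Every weak$^*$ limit of the associated random subgroups is discrete with probability at least $1-c$. If all $\Gamma_i$ equal one lattice, every weak$^*$ limit of $(\mu_i)$ has mass at least $1-c$.
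\end{cor}

Theorem~\ref{thm:entropy} comes from an estimate along $U$, which we prove for two kinds of $G$-spaces.
\begin{itemize}
\item[(a)] $X=G/\Gamma$ as above. In this case we put $E=\g$.
\item[(b)] $X$ is the space of unimodular lattices in a finite-dimensional real representation $E$ of $G$. Here $E$ carries a Euclidean norm, and $\hgt(x)^{-1}$ is the length of a shortest nonzero vector of $x$.
\end{itemize}
Let $m_U$ be Haar measure on $U$, let $B_r$ be the ball of radius $r$ in $U$ (see \S\ref{sec:metric}), and put
\[
J_{M,N}(x)=\#\{0\le n<N:\hgt(a_nx)\ge M\}.
\]

\begin{thm}\label{thm:measure}
In both cases, for every $\epsilon>0$ and $x\in X$ there are $M$ and $C$ such that
\[
m_U\{u\in B_{1/2}:J_{M,N}(ux)\ge pN\}\le Ce^{-(p\kappa-\epsilon)N}
\]
for all $p\in[0,1]$ and $N\ge1$. In case (a), $M$ does not depend on $\Gamma$ or $x$.
\end{thm}

\begin{cor}\label{cor:dim}
Let $\gamma_+$ be the largest eigenvalue of $\ad H$, and let $p\in(0,1]$. In both cases and for every $x\in X$, the set of $u\in U$ with $\limsup_N J_{M,N}(ux)/N\ge p$ for all $M$ has Hausdorff dimension at most $\dim U-p\kappa/\gamma_+$.
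\end{cor}

For $G=\SL_{m+n}(\R)$ and the flow associated with $m\times n$ matrices, this bound is $mn-p\,mn/(m+n)$. It was obtained in \cite{KKLM} for the standard representation, where it is sharp \cite{DFSU}. By Corollary~\ref{cor:dim} it holds in every representation and for every discrete subgroup. Positivity of the codimension on finite volume quotients is due to Guan and Shi \cite{GS}, and general representations of $\SL_2(\R)$ were used by Khalil \cite{Kh}. For recent sharp results on weighted singular vectors see \cite{Mi} and its references.

The usual height functions are built from covolumes of rational subspaces, with one exponent for each dimension \cite{EMM,KKLM}. A general discrete group has no such subspaces. We use instead a distance to the thick part with values in the Weyl chamber, and we show that it grows no faster than an explicit walk reflected at the walls. The main input is a comparison lemma: in every representation, highest weight vectors are the easiest to keep short. We prove it by a degeneration in the affine Grassmannian.

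Several ingredients have earlier sources. Gelander, Levit and Margulis \cite{GLM} constructed a Margulis function on the space of all discrete subgroups, with a small exponent, from Zassenhaus neighborhoods and the expansion of nilpotent subalgebras. We use both of these ideas. The use of concavity to isolate a flag comes from \cite{Gr,EMM}. Linear functionals and the polygon underlying \eqref{eq:kappa} appear for $\SL_n(\Z)$ in \cite{Mo1,Mo2}. The comparison lemma is analogous to the semicontinuity of singularity exponents \cite{DK}.

In \S\ref{sec:prelim} we derive Theorem~\ref{thm:entropy} and the corollaries from Theorem~\ref{thm:measure}. In \S\ref{sec:measure} we reduce Theorem~\ref{thm:measure} to the existence of a height function, which is constructed in \S\ref{sec:setup} and \S\ref{sec:construction}. The last section proves Theorem~\ref{thm:sharp}.

\section{Preliminaries}\label{sec:prelim}

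\subsection{Entropy, covers and separated sets}
Let $d_X$ be the metric on $G/\Gamma$ induced by a right invariant Riemannian metric on $G$. Put $d_N(x,y)=\max_{0\le n<N}d_X(T^nx,T^ny)$.

\begin{lem}\label{lem:entropy}
(i) Let $\mu$ be ergodic and $\mu(Y)>0$. Suppose that for every $r>0$ the set $Y$ can be covered by $O_r(e^{\beta N})$ sets of $d_N$-diameter at most $r$. Then $h_\mu(T)\le\beta$.

(ii) Let $Q$ be compact and $r>0$. For infinitely many $N$, let $E_N$ be a nonempty finite set which is $r$-separated for $d_N$ and satisfies $T^nE_N\subset Q$ for $0\le n<N$. Then some weak$^*$ limit $\mu$ of the measures $(N|E_N|)^{-1}\sum_{x\in E_N}\sum_{n<N}\delta_{T^nx}$ is an invariant probability measure with $h_\mu(T)\ge\limsup\frac1N\log|E_N|$.
\end{lem}

\begin{proof}
For (i) we follow \cite{Kat}. Let $\mathcal Q$ be a finite partition and $\eta>0$. Choose compact subsets of its atoms of total measure greater than $1-\eta$, and let $r$ be smaller than their mutual distances. By the ergodic and Shannon--McMillan--Breiman theorems there is $Y'\subset Y$ of positive measure with the following two properties for large $N$. Each point of $Y'$ is outside these compact sets at most $2\eta N$ times before time $N$. Its atom in $\bigvee_{n<N}T^{-n}\mathcal Q$ has measure at most $e^{-(h_\mu(T,\mathcal Q)-\eta)N}$.

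Two points of $Y'$ in the same covering set have names that differ in at most $4\eta N$ places. Hence
\[
\mu(Y')\ll e^{(\beta-h_\mu(T,\mathcal Q)+\eta)N}\,|\mathcal Q|^{4\eta N}\sum_{j\le4\eta N}\binom Nj .
\]
Let $N\to\infty$ and then $\eta\to0$.

Part (ii) is the construction in the proof of \cite[Theorem 8.6]{Wa}, applied to the one-point compactification of $X$. The limit is supported on $Q$.
\end{proof}

\subsection{The metric on $U$ and a random walk}\label{sec:metric}
Give $U$ a right invariant Riemannian metric $d$ for which the eigenspaces of $\ad H$ are orthogonal. Let $B_r$ be the open ball of radius $r$ about $1$, put $B=B_1$, and normalize $m_U(B)=1$. Let $\gamma_->0$ be the least eigenvalue of $\ad H$ on $\fu$. For $t\ge0$, the map $u\mapsto a_{-t}ua_t$ multiplies distances by a factor between $e^{-\gamma_+t}$ and $e^{-\gamma_-t}$, and multiplies $m_U$ by $e^{-ht}$. A set $a_{-t}Ba_tu$ is called a \emph{$t$-box}.

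Let $P$ be the group of $g\in G$ for which $\{a_tga_{-t}:t\ge0\}$ is bounded. These conjugations are uniformly Lipschitz on $P$, and the product map $P\times U\to G$ is a diffeomorphism onto an open set. In terms of the operator norm on $E$ we have
\begin{equation}\label{eq:ht}
\hgt(gx)\le\|g^{-1}\|\hgt(x).
\end{equation}

Let $\tau$ be an integer with $e^{-\gamma_-\tau}\le1/3$. Let $u_1,u_2,\dots$ be independent with law $m_U|_B$, and put $x_0=x$ and $x_j=a_\tau u_jx_{j-1}$. Then $x_n=a_{n\tau}\mathbf u_nx$, where
\[
\mathbf u_n=(a_{-(n-1)\tau}u_na_{(n-1)\tau})\cdots(a_{-\tau}u_2a_\tau)\,u_1 .
\]
Here $\mathbf u_n=vu_1$ with $v\in B_{1/2}$ independent of $u_1$. The same observation applies from step $j$ on. Therefore
\begin{equation}\label{eq:walk}
m_U|_{B_{1/2}}\le\operatorname{law}(\mathbf u_n)\le m_U|_{B_2},\qquad a_{j\tau}\mathbf u_nx\in B_2x_j\quad(0\le j\le n).
\end{equation}
By \eqref{eq:ht} there is $C_\tau$, independent of $\Gamma$ and $x$, such that
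\begin{equation}\label{eq:walkht}
C_\tau^{-1}\hgt(x_j)\le\hgt(a_t\mathbf u_nx)\le C_\tau\hgt(x_j)\qquad(j\le n,\ j\tau\le t\le(j+1)\tau).
\end{equation}

\subsection{The constant $\kappa$}\label{sec:kappa}
The number $\lambda(H)$ is the top eigenvalue of $H$ in the representation with highest weight $\lambda$, and also in its conjugate. So $H\in\fa$. Also $h=2\rho(H)$. For $\nu\in\Pi$, all terms of $\ell(\nu)=\sum_k\omega_k(H-\nu)$ are nonnegative. Hence $\kappa\ge\min_k\omega_k(H)>0$.

Let $G=\SL_n(\R)$ and $H_1\ge\dots\ge H_m\ge0\ge H_{m+1}\ge\dots\ge H_n$. The point
\[
\nu=(0,H_1,\dots,H_{m-1},H_m+H_{m+1},H_{m+2},\dots,H_n)
\]
lies in $\Pi$, and it has $\omega_1(\nu)=0$ and $\ell(\nu)=H_1+\dots+H_m$.

Conversely, let $\nu\in\Pi$ and $\omega_k(\nu)\le0$. By the symmetry $H\mapsto(-H_n,\dots,-H_1)$ we may assume $k\le m$. For $k\le j\le m$ we have $\omega_j(\nu)\le H_1+\dots+H_{j-k}$, so $\omega_j(H-\nu)\ge H_{j-k+1}+\dots+H_j$. Summing over $j$ gives $\ell(\nu)\ge H_1+\dots+H_m$. Thus $\kappa=\sum_j\max(H_j,0)$.

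\subsection{Some deductions}
Assume Theorem~\ref{thm:measure}, and let $\epsilon,x,M$ be as there. Put $M'=M\sup_{v\in B}\|v\|$ and
\[
Z_N(p)=\{u\in B_{1/4}:J_{M',N}(ux)\ge pN\}.
\]
For $r<1/4$, take a maximal family of disjoint sets $a_{-N}B_ra_Nu$ with $u\in Z_N(p)$. By \eqref{eq:ht} they all lie in the set estimated in Theorem~\ref{thm:measure}. Comparing volumes, we find that
\begin{equation}\label{eq:cover}
Z_N(p)\text{ is covered by }O_r(e^{(h-p\kappa+\epsilon)N})\text{ sets }a_{-N}B_{2r}a_Nu,\quad u\in B_{1/4}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Both sides are affine under ergodic decomposition, so let $\mu$ be ergodic. Fix a compact neighborhood $\mathcal O$ of $1$ in $P$, independent of $\Gamma$. By \eqref{eq:ht} there is $M''$, independent of $\Gamma$, such that $J_{M'',N}(gy)\le J_{M',N}(y)$ for all $g\in\mathcal O$, $y\in X$ and $N\ge1$.

Choose $x$ with $\mu(\mathcal OB_{1/4}x)>0$, and put $p=\max(0,\mu(X_{\ge M''})-\epsilon)$. By the ergodic theorem, some set $Y$ of positive measure lies in $\mathcal OZ_N(p)x$ for all large $N$. Cover $\mathcal O$ by finitely many small sets and apply \eqref{eq:cover}. This verifies the hypothesis of Lemma~\ref{lem:entropy}(i) with $\beta=h-p\kappa+\epsilon$. Hence $h_\mu(T)\le h-\kappa\mu(X_{\ge M''})+(\kappa+1)\epsilon$.
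\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chab}]
For large $M$, consider the closed subgroups that contain no $\exp Y$ with $0<\|Y\|<1/M$. They are discrete, and they form a closed subset of the Chabauty space. For suitable $M$, Theorem~\ref{thm:entropy} gives this subset probability at least $1-c-\epsilon$ for all large $i$, and hence also in the limit. For a fixed lattice, apply the same argument to the compact set $\{\hgt\le M\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dim}]
Countably many right translates of $B_{1/4}$ cover $U$, so it suffices to consider $u\in B_{1/4}$. For $p'<p$, each $u$ in question lies in $Z_N(p')$ for infinitely many $N$. An $N$-box contains a ball of radius $e^{-\gamma_+N}$. Comparing volumes, we can cover it by $O(e^{(\gamma_+\dim U-h)N})$ such balls. By \eqref{eq:cover}, the set $Z_N(p')$ is covered by $O(e^{(\gamma_+\dim U-p'\kappa+\epsilon)N})$ of them. Summing over $N$ bounds the dimension by $\dim U-(p'\kappa-\epsilon)/\gamma_+$.
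\end{proof}

\section{The proof of Theorem~\ref{thm:measure}}\label{sec:measure}

We need the following height function.

\begin{thm}\label{thm:main}
Let $\delta>0$, let $\tau$ be a sufficiently large integer, and let $x\in X$. There are a Borel function $F:X\to[1,\infty]$ and a constant $C$ such that
\begin{enumerate}
\item[(i)] $F(x)<\infty$;
\item[(ii)] $\hgt(y)\le CF(y)^C$ for all $y\in X$;
\item[(iii)] $\int_BF(a_\tau uy)\,du\le e^{(\delta-\kappa)\tau}F(y)+e^{\delta\tau}$ for all $y\in X$.
\end{enumerate}
In case (a), neither $C$ nor the lower bound for $\tau$ depends on $\Gamma$ or $x$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
Take $\delta=\epsilon/2$ and $\tau\ge2\epsilon^{-1}\log2$. The integral in (iii) is always at most $2e^{\delta\tau}F(y)$. If $F(y)\ge e^{\kappa\tau}$, it is at most $2e^{(\delta-\kappa)\tau}F(y)$.

Run the walk of \S\ref{sec:metric} from $x$, and let $I_n$ be the number of $j<n$ with $F(x_j)\ge e^{\kappa\tau}$. Then $e^{-\epsilon\tau n}e^{\kappa\tau I_n}F(x_n)$ is a supermartingale. Since $F\ge1$,
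\[
\operatorname{Prob}(I_n\ge q)\le F(x)\,e^{\epsilon\tau n-\kappa\tau q}.
\]
By (ii), choose $M$ so that $\hgt(y)\ge M/C_\tau$ implies $F(y)\ge e^{\kappa\tau}$. Let $n=\lceil N/\tau\rceil$. By \eqref{eq:walkht}, the inequality $J_{M,N}(\mathbf u_nx)\ge pN$ implies $I_n\ge pN/\tau$. The theorem now follows from \eqref{eq:walk}.
\end{proof}

\section{Initial setup and comparison lemma}\label{sec:setup}

This section does not involve $\Gamma$. Let $\mathbf G$ be the simply connected complex group with Lie algebra $\g_\C$. Let $\mathbf N$ be the unipotent radical of its Borel subgroup given by the positive roots.

We recall a theorem of Mirkovi\'c and Vilonen \cite[Theorem 3.2]{MV}. The affine Grassmannian $\mathbf G(\C((z)))/\mathbf G(\C[[z]])$ is the disjoint union of the $\mathbf N(\C((z)))$-orbits $S_\nu$ of the points $z^\nu$, where $\nu$ runs over the cocharacters. For a dominant cocharacter $H$, let $\overline{\mathrm{Gr}}{}^H$ be the closure of the $\mathbf G(\C[[z]])$-orbit of $z^H$. It is a projective variety. If $S_\nu$ meets it, then
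\begin{equation}\label{eq:MV}
\nu\in\conv(WH)\qquad\text{and}\qquad\dim\bigl(S_\nu\cap\overline{\mathrm{Gr}}{}^H\bigr)=\rho(H+\nu).
\end{equation}

Let $V_1,\dots,V_r$ be irreducible finite-dimensional complex representations of $G$, with highest weights $\lambda_1,\dots,\lambda_r$. Put $\mathbb P=\prod_i\mathbb P(V_i)$.

\begin{lem}[Comparison lemma]\label{lem:comp}
Let $w_i\in V_i$ be nonzero vectors with $Hw_i=\chi_iw_i$. Let $\mathfrak s$ be the subalgebra of $\fu$ that annihilates all $w_i$. There is $\nu\in\Pi$ such that
\[
\lambda_i(\nu)\le\chi_i\ \text{ for all }i,\qquad\tr(\ad H|\mathfrak s)\le h-\ell(\nu).
\]
\end{lem}

\begin{proof}
Note that $h-\ell(\nu)=\rho(H+\nu)$. Add the conjugate vectors $\bar w_i\in\bar V_i$ to the list. They have the same eigenvalues and are annihilated by $\mathfrak s$. It then suffices to find $\nu$ in $\conv(WH)$, because we can replace $\nu$ by $(\nu+\bar\nu)/2$. The remaining statement concerns only $\g_\C$ and the $\ad H$-stable subalgebra $\mathfrak s_\C$ of $\fu_\C$.

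Let $\ft_0$ be the smallest rational subspace of $\ft$ that contains $H$. Weights that agree at $H$ agree on $\ft_0$. So the $w_i$ are eigenvectors of $\ft_0$, and $\ft_0$ normalizes $\mathfrak s_\C$. Elements of $\ft_0$ close to $H$ are dominant and define the same $\fu_\C$. The assertion is homogeneous in $H$ and passes to limits. We may therefore assume that $H$ is a cocharacter. Then the $\chi_i$ are integers.

For $\mathbf v=([v_1],\dots,[v_r])\in\mathbb P$, define
\[
Z(\mathbf v)=\{g\mathbf G(\C[[z]])\in\overline{\mathrm{Gr}}{}^H:\ g^{-1}v_i\in z^{-\chi_i}V_i[[z]]\text{ for all }i\}.
\]
The condition says that $z^{\chi_i}v_i$ lies in the lattice $gV_i[[z]]$. So these sets are the fibers of a closed $\mathbf G$-invariant subvariety of $\mathbb P\times\overline{\mathrm{Gr}}{}^H$.

Put $q=\tr(\ad H|\mathfrak s)$ and $\mathbf S=\exp\mathfrak s_\C$. The fiber over $([w_1],\dots,[w_r])$ contains the $\mathbf S(\C[[z]])$-orbit of $z^H$. The stabilizer of $z^H$ in this group is $z^H\mathbf S(\C[[z]])z^{-H}$, so the orbit has dimension $q$.

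For a proper map, fiber dimension is upper semicontinuous on the base. Hence the set of $\mathbf v$ with $\dim Z(\mathbf v)\ge q$ is nonempty, closed and $\mathbf G$-invariant. By Borel's fixed point theorem it contains the tuple $\mathbf v^+$ of highest weight lines.

For $g\in\mathbf N(\C((z)))z^\nu$ and a highest weight vector $v_i$ we have $g^{-1}v_i=z^{-\lambda_i(\nu)}v_i$. So $Z(\mathbf v^+)$ is the finite union of the sets $S_\nu\cap\overline{\mathrm{Gr}}{}^H$ with $\lambda_i(\nu)\le\chi_i$ for all $i$. One of them has dimension at least $q$, and \eqref{eq:MV} finishes the proof.
\end{proof}

We now pass to arbitrary vectors, with an estimate that is uniform in them. Fix norms on the $V_i$.

\begin{prop}\label{prop:linear}
Let $\delta>0$ and let $\tau$ be sufficiently large. For all nonzero $w_i\in V_i$ there is a Borel map $\nu:B\to\Pi$ such that
\[
\|a_\tau uw_i\|\ge e^{\tau\lambda_i(\nu(u))-\delta\tau}\|w_i\|\quad(u\in B,\ 1\le i\le r),\qquad\int_Be^{\tau\ell(\nu(u))}\,du\le e^{\delta\tau}.
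\]
\end{prop}

\begin{proof}
We may take Hermitian norms for which the eigenspaces of $H$ are orthogonal. For a tuple $\chi=(\chi_i)$ of eigenvalues, let $\mathcal F_\chi\subset\mathbb P$ be the product of the projectivized eigenspaces. For $\eta<1/2$, let $\mathcal F_\chi(\eta)$ be the set of $([v_i])$ such that each $v_i$ is at distance less than $\eta\|v_i\|$ from the $\chi_i$-eigenspace. These sets are disjoint.

The trace in Lemma~\ref{lem:comp} takes finitely many values on $\mathcal F_\chi$. Let $\nu_\chi$ be given by the lemma at a point where it is largest. We also introduce a symbol $*$ and put $\nu_*=H$.

\emph{One step.} Let $U'$ be a connected subgroup of $U$ normalized by the $a_t$, and let $q$ be the trace of $\ad H$ on its Lie algebra. Then $U'\cap\overline{B_2}$ is covered by $C_0e^{sq}$ $s$-boxes, with $C_0$ independent of $U'$ and of $s\ge0$. To see this, take a maximal family of disjoint sets $(a_{-s}B_{1/2}a_s\cap U')u$ with $u\in U'\cap\overline{B_2}$, and compare volumes in $U'$. The ratio of the volumes of $U'\cap B_3$ and $U'\cap B_{1/2}$ is uniformly bounded, since Haar measure is Lebesgue measure in exponential coordinates.

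Fix $s$ with $\log(2C_0)<\delta s/2$. We claim that there is $\eta>0$ such that, for all $\mathbf v\in\mathbb P$ and all $\chi$,
\begin{equation}\label{eq:step}
\{u\in\overline B:u\mathbf v\in\mathcal F_\chi(\eta)\}\ \text{ is covered by }C_0e^{s(h-\ell(\nu_\chi))}\text{ $s$-boxes.}
\end{equation}
Boxes are open and $\mathbb P$ is compact, so it suffices to prove this with $\mathcal F_\chi$ in place of $\mathcal F_\chi(\eta)$. Suppose that $u_0\mathbf v$ and $u\mathbf v$ both lie in $\mathcal F_\chi$. An element of $U$ changes an eigenvector only by components with larger eigenvalues. So $uu_0^{-1}$ lies in the stabilizer $U'$ of $u_0\mathbf v$. The set in question is thus contained in $(U'\cap\overline{B_2})u_0$, and the claim follows from the choice of $\nu_\chi$. Taking $U'=U$ gives the bound in \eqref{eq:step} for all of $\overline B$, with $\nu_*$ in place of $\nu_\chi$.

\emph{Itineraries.} Let $N=\lfloor\tau/s\rfloor$ and $\mathbf w=([w_i])$. For $u\in B$ and $0\le n<N$, put $\chi^n=\chi$ if $a_{ns}u\mathbf w\in\mathcal F_\chi(\eta)$, and put $\chi^n=*$ if there is no such $\chi$.

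The ratio of the norms of two nonzero eigencomponents of $a_{ns}uw_i$ is an increasing or decreasing exponential in $n$. Hence $*$ occurs a bounded number of times, and the eigenvalue of the largest component is nondecreasing in $n$. So there are $N^{O(1)}$ itineraries, with constants depending on $s$ and $\eta$ but not on $\mathbf w$. Define
\[
\nu(u)=\frac1N\sum_{n<N}\nu_{\chi^n}.
\]

A point $u=a_{-ns}va_{ns}u'$ of an $ns$-box satisfies $a_{ns}u\mathbf w=v(a_{ns}u'\mathbf w)$. So we can apply \eqref{eq:step} inductively. The points with a given itinerary are covered by $C_0^Ne^{Ns(h-\ell(\nu(u)))}$ $Ns$-boxes, each of measure $e^{-Nsh}$. This gives $\int_Be^{\tau\ell(\nu(u))}du\ll N^{O(1)}C_0^N$.

Finally, if $([v_i])\in\mathcal F_\chi(\eta)$, then
\[
\|a_sv_i\|\ge\tfrac12e^{s\chi_i}\|v_i\|\ge\tfrac12e^{s\lambda_i(\nu_\chi)}\|v_i\|.
\]
The steps marked $*$ cost a bounded factor, so $\|a_\tau uw_i\|\gg2^{-N}e^{\tau\lambda_i(\nu(u))}\|w_i\|$. Both assertions follow for large $\tau$.
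\end{proof}

Let $\ft^+$ be the closed dominant chamber and $\fa^+=\fa\cap\ft^+$. Let $R:\ft\to\ft^+$ be the nearest point projection for the Killing form. It is $1$-Lipschitz and maps $\fa$ to $\fa^+$. Moreover,
\begin{equation}\label{eq:R}
R(\xi)=\xi+\sum_{i\in I}z_i\alpha_i^\vee,\qquad z_i\ge0,\quad I=\{i:\alpha_i(R(\xi))=0\}.
\end{equation}
The next lemma provides a Lyapunov function for the reflected walk $\xi\mapsto R(\xi-t\nu)$.

\begin{lem}\label{lem:chamber}
There is a function $\Phi$ on $\fa$ which is a maximum of finitely many linear forms, is positive on $\fa^+\setminus\{0\}$, and satisfies
\[
\Phi(R(\xi-t\nu))\le\max\{0,\ \Phi(\xi)+t(\ell(\nu)-\kappa)\}\qquad(\xi\in\fa^+,\ \nu\in\Pi,\ t>0).
\]
\end{lem}

\begin{proof}
Put $\varpi_k=(\omega_k+\bar\omega_k)/2$, which agrees with $\omega_k$ on $\fa$. Let $\Omega$ be the closed convex set of bar-invariant $\lambda\in\ft^*$ such that $\ell(\nu)+\lambda(\nu)\ge\kappa$ for all $\nu\in\Pi$. The function $\Psi(\phi)=\max_{\sigma\in W}\phi(\sigma H)$ is convex and $W$-invariant. It equals $\max_\Pi\phi$ when $\phi$ is bar-invariant. So for bar-invariant $\lambda$,
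\[
\lambda\in\Omega\iff\Psi(\rho-\lambda)\le\rho(H)-\kappa .
\]
By \eqref{eq:kappa} and linear programming duality, there is $\theta\ge0$ with $\theta\varpi_k\in\Omega$. Let $\theta_k$ be the least such $\theta$. It is positive because $\ell(H)=0$. Define $\Phi=\max_k\theta_k\varpi_k$.

Let $\xi'=R(\xi-t\nu)$, which we may assume to be nonzero, and let $I=\{i:\alpha_i(\xi')=0\}$. Choose $k$ with $\Phi(\xi')=\theta_k\varpi_k(\xi')$. Write $\varpi_k=\eta+\zeta$, where $\zeta$ is in the span of the $\alpha_i$ with $i\in I$, and $\eta(\alpha_i^\vee)=0$ for $i\in I$. Both terms are bar-invariant. The inverse of a Cartan matrix is nonnegative, so $\zeta$ is a nonnegative combination of simple roots. It follows that $\eta=\sum_{j\notin I}y_j\varpi_j$ with $y_j\ge0$. Also $\eta(\xi')=\varpi_k(\xi')>0$.

We claim that $\theta_k\eta\in\Omega$. Granting this, \eqref{eq:R} gives
\[
\Phi(\xi')=\theta_k\eta(\xi')=\theta_k\eta(\xi)-t\theta_k\eta(\nu)\le\theta_k\varpi_k(\xi)+t(\ell(\nu)-\kappa),
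\]
which proves the lemma.

If $k\notin I$, then $\eta=\varpi_k$ and the claim is clear. Let $k\in I$ and put $\theta=(\sum_jy_j/\theta_j)^{-1}$. Then $\theta\eta$ is a convex combination of the $\theta_j\varpi_j$. Hence $\theta\eta\in\Omega$ and $\theta\eta(\xi')\le\Phi(\xi')=\theta_k\eta(\xi')$. In particular $\theta\le\theta_k$.

Let $I'=I\setminus\{k,\bar k\}$. Let $\sigma_I,\sigma_{I'}$ be the longest elements of the corresponding subgroups of $W$, and let $\rho_I,\rho_{I'}$ be the half sums of their positive roots. The element $\sigma_{I'}\sigma_I$ fixes $\eta$ and sends $\rho$ to $\rho-2(\rho_I-\rho_{I'})$. The form $2(\rho_I-\rho_{I'})$ lies in the span of the $\alpha_i$ with $i\in I$. It vanishes on $\alpha_i^\vee$ for $i\in I'$, and it takes the same positive value on $\alpha_k^\vee$ and $\alpha_{\bar k}^\vee$. So it equals $\theta^*\zeta$ for some $\theta^*>0$.

Consequently, for every real $b$, the convex function $s\mapsto\Psi(\rho-b\eta-s\zeta)$ takes the same value at $0$ and at $\theta^*$. It is at most this value on $[0,\theta^*]$, and at least this value on $[\theta^*,\infty)$. There are two cases.
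\begin{itemize}
\item If $\theta_k\ge\theta^*$, then $\Psi(\rho-\theta_k\eta)\le\Psi(\rho-\theta_k\varpi_k)$, so $\theta_k\eta\in\Omega$.
\item If $\theta_k<\theta^*$, then $\Psi(\rho-\theta\varpi_k)\le\Psi(\rho-\theta\eta)$, so $\theta\varpi_k\in\Omega$. The minimality of $\theta_k$ forces $\theta=\theta_k$, and again $\theta_k\eta\in\Omega$.\qedhere
\end{itemize}
\end{proof}

\section{Construction}\label{sec:construction}

In this section we prove Theorem~\ref{thm:main}. Let $D=\dim E$. Implied constants depend only on $G$, $H$ and the normed space $E$.

We first attach to each $y\in X$ a discrete subgroup $L_y$ of $E$. In case (b), $L_y$ is the lattice $y$ itself. In case (a), $L_y$ is the additive group generated by
\[
\Sigma_y=\{Y\in\g:\|Y\|<r_0,\ \exp(Y)y=y\},
\]
with $r_0$ as in the next lemma.

\begin{lem}\label{lem:zass}
There are $r_0>0$ and an integer $m_0\ge1$, independent of $\Gamma$ and $y$, such that $L_y$ is discrete, $L_y$ lies in a nilpotent subalgebra of $\g$, and $\exp(m_0Y)y=y$ for all $Y\in L_y$.
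\end{lem}

\begin{proof}
Take $r_0$ so small that $\exp$ is injective on the ball of radius $r_0$. By the Zassenhaus--Kazhdan--Margulis theorem \cite[Theorem 8.16]{Ra}, we can also arrange that $\exp\Sigma_y$ lies in a connected nilpotent Lie subgroup of $G$. In a suitable basis of $\g_\C$, this subgroup acts by block diagonal matrices whose blocks are scalar plus strictly upper triangular. For $Y\in\Sigma_y$, the operator $\ad Y$ is the logarithmic series in $\Ad(\exp Y)$, so it has the same form. Hence $\Sigma_y$ generates a nilpotent subalgebra $\mathfrak n$, of class at most $D$.

Let $*$ be the Campbell--Hausdorff product on $\mathfrak n$. Then $\Delta=\{Y\in\mathfrak n:\exp(Y)y=y\}$ is a group under $*$, and $0$ is isolated in it. It remains to prove the standard fact that $m_0L_y\subset\Delta$.

Let $\fl_j$ be the additive group generated by the brackets of at least $j$ elements of $\Sigma_y$. There is an integer $q$, depending only on $D$, with two properties.
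\begin{itemize}
\item For any number of factors, $q(Y_1*\dots*Y_r-\sum Y_i)$ is an integer combination of brackets of at least two of the $Y_i$. This follows from Dynkin's formula.
\item A bracket of $j$ elements of $\Sigma_y$ differs from the corresponding group commutator by an element of $q^{-1}\fl_{j+1}$.
\end{itemize}

Suppose that $n\fl_{j+1}\subset\Delta$, which holds for $j=D$ and $n=1$. Let $Y\in\fl_j$. Modulo $\fl_{j+1}$, write $Y$ as a signed sum of brackets of length $j$. Let $Z\in\Delta$ be the product of the corresponding group commutators, raised to the powers $\pm q^3n$. The two properties give $Z-q^3nY\in qn\fl_{j+1}$. Then
\[
(-Z)*(q^3nY)\in n\fl_{j+1}\subset\Delta,
\]
so $q^3nY\in\Delta$. By downward induction on $j$, we can take $m_0=q^{3D}$.
\end{proof}

Decompose each $\bigwedge^jE_\C$, $1\le j\le D$, into irreducible representations. Denote their highest weights by $\lambda_i$, and the components of a vector $w$ by $w^{(i)}$. For $\xi\in\fa^+$ put
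\[
\|w\|_\xi=\max_ie^{\lambda_i(\xi)}\|w^{(i)}\|.
\]
For a nonzero discrete subgroup $\Lambda\subset E$, let $w_\Lambda$ be the wedge product of a basis and put $\|\Lambda\|_\xi=\|w_\Lambda\|_\xi$. The trivial group has $\|\{0\}\|_\xi=1$. Fix a regular element $\xi_0\in\fa^+$ such that $\lambda(\xi_0)\ge2$ for all nonzero dominant integral weights $\lambda$.

\begin{lem}\label{lem:norms}
Let $\Lambda,\Lambda'$ be subgroups of a discrete subgroup of $E$, and let $\xi\in\fa^+$.
\begin{enumerate}
\item[(i)] If $\Lambda$ and $\Lambda'$ are primitive, then $\|\Lambda\cap\Lambda'\|_\xi\,\|\Lambda+\Lambda'\|_\xi\ll\|\Lambda\|_\xi\,\|\Lambda'\|_\xi$.
\item[(ii)] If $E=\g$, and $\Lambda=\Lambda'\oplus\Z Y$ lies in a nilpotent subalgebra, then $\|\Lambda\|_\xi\gg\dist(Y,\R\Lambda')\,\|\Lambda'\|_\xi$.
\item[(iii)] If $E=\g$, and $\Lambda\ne0$ lies in a nilpotent subalgebra, then $w_\Lambda^{(i)}=0$ whenever $\lambda_i=0$.
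\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathbf K$ be a maximal compact subgroup of $\mathbf G$. Let $f_i$ be the highest weight coordinate on the $i$th summand. For all $k\in\mathbf K$,
\begin{equation}\label{eq:K}
e^{\lambda_i(\xi)}|f_i(kw^{(i)})|\ll\|e^\xi kw\|\ll\|w\|_\xi .
\end{equation}
If $w^{(i)}\ne0$, then $k\mapsto f_i(kw^{(i)})$ is a nonzero real analytic function on the connected group $\mathbf K$. A product of two such functions is again nonzero. By compactness, its maximum modulus is bounded below uniformly over unit vectors. So for any two vectors $w,w'$ there is one $k$ with $\|e^\xi kw\|\gg\|w\|_\xi$ and $\|e^\xi kw'\|\gg\|w'\|_\xi$.

Choose such a $k$ for $w_{\Lambda\cap\Lambda'}$ and $w_{\Lambda+\Lambda'}$, and put $g=e^\xi k$. Part (i) follows from \eqref{eq:K} and the classical determinant inequality
\[
\|gw_{\Lambda\cap\Lambda'}\|\,\|gw_{\Lambda+\Lambda'}\|\le\|gw_\Lambda\|\,\|gw_{\Lambda'}\|.
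\]

For (ii), let $\mathfrak b'$ be a Borel subalgebra of $\g_\C$ that contains $\Lambda$. Let $\pi$ be the projection of $\g_\C$ to the standard Borel subalgebra $\mathfrak b$ along the negative root spaces. The determinant of $\pi\circ\Ad k:\mathfrak b'\to\mathfrak b$ is a nonzero analytic function of $k$, since $\mathbf K$ acts transitively on Borel subalgebras. The set of Borel subalgebras is compact. Arguing as before, we find $k$ for which this determinant is bounded away from zero and $g=e^\xi k$ satisfies $\|gw_{\Lambda'}\|\gg\|\Lambda'\|_\xi$.

The element $e^\xi$ commutes with $\pi$ and has no eigenvalue smaller than $1$ on $\mathfrak b$. So $\|gY'\|\gg\|Y'\|$ for all $Y'\in\mathfrak b'$. Therefore
\[
\|\Lambda\|_\xi\gg\|gw_\Lambda\|=\|gw_{\Lambda'}\|\dist(gY,g\,\C\Lambda')\gg\|\Lambda'\|_\xi\dist(Y,\R\Lambda').
\]

For (iii), projection to a trivial summand is a $\mathbf G$-invariant alternating form $\varphi$ on $\g_\C$, of positive degree. We must show that $\varphi$ vanishes on $\mathfrak b$. Applying $\Ad(e^{-t\xi_0})$ and letting $t\to\infty$, we may replace all arguments by their components in $\ft_\C$. There $\varphi$ is $W$-invariant. To evaluate $\varphi(\alpha^\vee,Y_2,\dots,Y_j)$ we may assume that all $Y_i$ lie in $\ker\alpha$. The reflection in $\alpha$ then changes the sign of this value, so it is zero. The coroots span $\ft_\C$, and (iii) follows.
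\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\delta\le1$. It suffices to prove (iii) with $O(\delta)$ in place of $\delta$. Take $\tau$ so large that Proposition~\ref{prop:linear} applies to every list of at most $D$ of the irreducible summands above. In case (a) we also require $\delta\tau\ge D\log m_0$.

Let $A$ be a large multiple of $\tau$, and put
\[
S_\xi(\Lambda)=\log\|\Lambda\|_\xi+\psi(\rk\Lambda),\qquad\psi(j)=Aj(2D-j).
\]
Call $\xi\in\fa^+$ \emph{admissible} for $y$ if $S_\xi(\Lambda)\ge0$ for all subgroups $\Lambda$ of $L_y$. With $\Phi$ as in Lemma~\ref{lem:chamber}, define
\[
F(y)=\inf\{e^{\Phi(\xi)}:\xi\text{ is admissible for }y\}.
\]
In case (b) we also take $A$ so large that $0$ is admissible for $x$.

The set of admissible $\xi$ is stable under adding elements of $\fa^+$. So the infimum may be taken over a countable dense subset of $\fa^+$. For fixed $\xi$, admissibility is a countable family of Borel conditions on $y$. Hence $F$ is Borel.

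\emph{Properties (i) and (ii).} In case (b), property (i) holds by the choice of $A$. In case (a), Lemma~\ref{lem:norms}(iii) gives $\|\Lambda\|_{t\xi_0}\gg e^{2t}\|w_\Lambda\|$ for all nonzero $\Lambda\subset L_x$. The covolumes $\|w_\Lambda\|$ are bounded below because $L_x$ is discrete. So $t\xi_0$ is admissible for large $t$.

If $\xi$ is admissible for $y$, then every nonzero $Y\in L_y$ satisfies $\|Y\|\gg e^{-\psi(1)-O(|\xi|)}$. Since $|\xi|\ll\Phi(\xi)$ on $\fa^+$, this gives (ii).

\emph{The critical subgroups form a chain.} Let $\xi$ be admissible for $y$. Call a nonzero primitive subgroup $\Lambda$ of $L_y$ \emph{critical} if $S_\xi(\Lambda)\le A/2$. Suppose that two critical subgroups $\Lambda,\Lambda'$, of ranks $j\le j'$, are not nested. Their intersection and sum have ranks $j-n$ and $j'+n$ with $n\ge1$, and
\[
\psi(j)+\psi(j')-\psi(j-n)-\psi(j'+n)=2An(j'-j+n)\ge2A .
\]
By Lemma~\ref{lem:norms}(i),
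\[
0\le S_\xi(\Lambda\cap\Lambda')+S_\xi(\Lambda+\Lambda')\le A-2A+O(1),
\]
which is impossible for large $A$. So there are at most $D$ critical subgroups.

\emph{One step of the walk.} For each critical $\Lambda$, choose an index $i$ that attains the maximum in $\|\Lambda\|_\xi$. Apply Proposition~\ref{prop:linear} to the resulting vectors $w_\Lambda^{(i)}$ to obtain $\nu(u)$. If no subgroup is critical, take $\nu(u)=H$. For $u\in B$ put
\[
g=a_\tau u,\qquad\xi'=R(\xi-\tau\nu(u))+\delta\tau\xi_0 .
\]
We claim that $\xi'$ is admissible for $gy$.

Let $\Lambda$ be critical, with chosen index $i$. If $\lambda_i\ne0$, then \eqref{eq:R} gives
\[
\lambda_i(\xi')\ge\lambda_i(\xi)-\tau\lambda_i(\nu(u))+2\delta\tau .
\]
By Proposition~\ref{prop:linear}, $S_{\xi'}(g\Lambda)\ge S_\xi(\Lambda)+\delta\tau$. If $\lambda_i=0$, then $g$ fixes $w_\Lambda^{(i)}$, and $S_{\xi'}(g\Lambda)\ge S_\xi(\Lambda)$.

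If $\Lambda\neq0$ is primitive but not critical, then $|\xi'-\xi|\ll\tau$ gives
\[
S_{\xi'}(g\Lambda)\ge A/2-O(\tau)\ge\delta\tau .
\]
Passing to a subgroup of finite index only increases $S_{\xi'}$. In case (b) we have $L_{gy}=gL_y$, so the claim is proved.

In case (a), Lemma~\ref{lem:norms}(iii) excludes $\lambda_i=0$. Thus
\begin{equation}\label{eq:slack}
S_{\xi'}(g\Lambda)\ge\delta\tau\qquad\text{for all nonzero }\Lambda\subset L_y .
\end{equation}
We show that $S_{\xi'}(\Lambda)\ge0$ for $\Lambda\subset L_{gy}$ by induction on $j=\rk\Lambda$. The case $j=0$ is trivial. Take a Minkowski reduced basis $Y_1,\dots,Y_j$ of $\Lambda$ with $Y_j$ longest. Let $\Lambda'$ be generated by $Y_1,\dots,Y_{j-1}$. Then $\dist(Y_j,\R\Lambda')\gg\|Y_j\|$.

Suppose first that $m_0\|g^{-1}\|\|Y_j\|<r_0$. By Lemma~\ref{lem:zass}, all the vectors $m_0g^{-1}Y_i$ belong to $\Sigma_y$. So $m_0\Lambda\subset gL_y$, and \eqref{eq:slack} gives $S_{\xi'}(\Lambda)\ge\delta\tau-D\log m_0\ge0$.

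Otherwise $\|Y_j\|\ge e^{-O(\tau)}$. Since $\psi(j)-\psi(j-1)\ge A$, Lemma~\ref{lem:norms}(ii) gives
\[
S_{\xi'}(\Lambda)\ge S_{\xi'}(\Lambda')+A-O(\tau)\ge0 .
\]
This proves the claim. In case (a), all the conditions imposed on $\tau$ and $A$ are independent of $\Gamma$ and $x$.

\emph{Property (iii).} The claim, the subadditivity of $\Phi$ and Lemma~\ref{lem:chamber} give
\[
F(a_\tau uy)\le e^{\delta\tau\Phi(\xi_0)}\bigl(1+e^{\Phi(\xi)}e^{\tau\ell(\nu(u))-\kappa\tau}\bigr).
\]
Integrate over $B$ using Proposition~\ref{prop:linear}, and take the infimum over admissible $\xi$. We obtain
\[
\int_BF(a_\tau uy)\,du\le e^{O(\delta)\tau}+e^{(O(\delta)-\kappa)\tau}F(y).\qedhere
\]
\end{proof}

\section{The proof of Theorem~\ref{thm:sharp}}

As in \cite{Ka}, we join long excursions by means of mixing and then use separated sets.

Let $G$ be quasi-split. Its adjoint group has a $\Q$-form that is quasi-split over $\Q$ and split over $\Q(\sqrt{-1})$, with $\Q$-rank equal to the real rank. Let $\Gamma$ be an arithmetic lattice for this form. For $\SL_n(\R)$ we take $\Gamma=\SL_n(\Z)$.

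After conjugation, $\fa$ is the Lie algebra of a maximal $\Q$-split torus, and the positive restricted roots define a rational unipotent subgroup $N^+$. The form $\rho|_\fa$ is half the sum of these roots with multiplicities. The polytope $\Pi$ is the convex hull of the orbit of $H$ under the restricted Weyl group.

Let $k$ be an index at which \eqref{eq:kappa} is attained. Let $v\in\bigwedge\g$ be a rational vector spanning the top exterior power of the nilradical of the corresponding maximal parabolic subalgebra. It is fixed by $N^+$, and $\fa$ acts on it by a positive multiple $\lambda$ of $\omega_k$. The orbit $\Gamma v$ lies in a lattice. Hence
\begin{equation}\label{eq:mahler}
\inf\{\|gv\|:g\Gamma\in Q\}>0\qquad\text{for every compact }Q\subset X .
\end{equation}
We use a norm for which the eigenspaces of $H$ are orthogonal.

\begin{lem}\label{lem:exc}
There are $w\in Gv$, an open neighborhood $\mathcal O$ of $1$ in $G$, and $C$, such that for all $g\in\mathcal O$ and $t\ge0$,
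\[
m_U\{u\in B_{1/2}:\|a_sugw\|\le C\text{ for all }0\le s\le t\}\ge C^{-1}e^{-\kappa t}.
\]
\end{lem}

\begin{proof}
Say that a vector $w$ has \emph{type} $(\chi,c)$ if for every neighborhood $\mathcal V$ of $1$ in $U$ there is $C$ with
\[
m_U\{u\in\mathcal V:\|a_tuw\|\le Ce^{\chi t}\}\ge C^{-1}e^{-ct}\qquad(t\ge0).
\]
For $g$ in a compact subset of $P$ we have $\|a_tgw'\|\asymp\|a_tw'\|$, uniformly in $w'$ and $t\ge0$. Writing elements of $G$ near $1$ in $PU$, we see that the definition is unchanged if $U$ and $m_U$ are replaced by $G$ and its Haar measure.

This has two consequences. First, by conjugation, $gw$ has the same types as $w$ for $g\in P$. Second, by right translation, the estimate for a given $\mathcal V$ holds for $gw$ uniformly over $g$ in a small neighborhood of $1$ in $G$. Since $s\mapsto\|a_sugw\|^2$ is convex, it therefore suffices to find $w\in Gv$ of type $(0,\kappa)$.

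The minimum of $\ell$ on $\Pi\cap\{\lambda\le0\}$ is attained at a vertex of this polytope. That vertex lies on an edge of $\Pi$, and the endpoints of an edge differ by a reflection. So there are $q\in[0,1]$, a positive restricted root $\alpha$, and vertices $\nu_1$ and $\nu_2=s_\alpha\nu_1$ of $\Pi$, such that
\[
\alpha(\nu_1)<0,\qquad q\lambda(\nu_1)+(1-q)\lambda(\nu_2)\le0,\qquad q\ell(\nu_1)+(1-q)\ell(\nu_2)=\kappa .
\]

Choose $\sigma_1\in G$ normalizing $\fa$ with $\Ad(\sigma_1)\nu_1=H$. Choose $Y_\pm\in\g_{\pm\alpha}$ forming an $\mathfrak{sl}_2$-triple with $\alpha^\vee$. The element $\sigma=e^{Y_+}e^{-Y_-}e^{Y_+}$ represents $s_\alpha$. Put $\sigma_2=\sigma_1\sigma$ and $w_i=\sigma_iv$. Then $a_tw_i=e^{t\lambda(\nu_i)}w_i$. Since $e^{-Y_-}v=e^{-Y_+}\sigma v$ and $\alpha(\nu_1)<0$, we have
\begin{equation}\label{eq:bruhat}
u_0w_1\in Pw_2,\qquad\text{where }u_0=\sigma_1e^{-Y_-}\sigma_1^{-1}\in U .
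\end{equation}

The group $U_i=U\cap\sigma_iN^+\sigma_i^{-1}$ fixes $w_i$. The trace of $\ad H$ on its Lie algebra is
\[
\sum_{\beta>0}\max(\beta(\nu_i),0)\dim\g_\beta=\rho(\nu_i)+\rho(H)=h-\ell(\nu_i).
\]
So $u\mapsto a_{-t}ua_t$ multiplies the invariant measure on $U/U_i$ by $e^{-t\ell(\nu_i)}$. Let $\mathcal V_i$ be a compact neighborhood of $1$ in $U_i$, and let $Z$ be a compact subset of a fixed bounded set in $U$. Then
\begin{equation}\label{eq:pull}
m_U(a_{-t}Za_t\mathcal V_i)\gg e^{-t\ell(\nu_i)}m_U(Z),\qquad a_{t+s}(a_{-t}ua_t)\mathcal V_iw_i=\{e^{t\lambda(\nu_i)}a_suw_i\}.
\end{equation}

Take $i=2$, $s=0$, and a small ball for $Z$. This shows that $w_2$ has type $(\lambda(\nu_2),\ell(\nu_2))$. By \eqref{eq:bruhat}, so does $u_0w_1$. Thus for every $s\ge0$ there is a compact set $Z_s\subset\overline Bu_0$ with $m_U(Z_s)\gg e^{-s\ell(\nu_2)}$, on which $\|a_suw_1\|\ll e^{s\lambda(\nu_2)}$.

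Now apply \eqref{eq:pull} with $i=1$, $s=(1-q)t$ and $Z=Z_s$, and with $qt+t_0$ in place of $t$. If $t_0$ is a large constant and $\mathcal V_1$ is small, the resulting set lies in any prescribed neighborhood of $1$. It has measure $\gg e^{-\kappa t}$, and $\|a_{t+t_0}uw_1\|\ll1$ on it. So $w_1$ has type $(0,\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We use the walk of \S\ref{sec:metric}, with any allowed $\tau$. The flow $a_t$ is mixing for the invariant probability measure $m_X$, so expanding translates of $B_{1/2}$ equidistribute, uniformly on compact sets of base points \cite[\S2]{KM}. By \eqref{eq:walk}, for every nonempty open $O\subset X$ and every compact set of starting points,
\begin{equation}\label{eq:mix}
\operatorname{Prob}(x_n\in O)\ge\tfrac12m_U(B_{1/2})\,m_X(O)\qquad\text{for all large }n .
\end{equation}

Let $Q$ be a compact set with nonempty interior, outside of which $\hgt\ge C_\tau M$. Let $w$ and $\mathcal O$ be as in Lemma~\ref{lem:exc}. Choose $g_0$ such that $g_0v$ is a very small multiple of $w$, and put $O=\mathcal Og_0\Gamma$. By Lemma~\ref{lem:exc}, \eqref{eq:mahler} and \eqref{eq:walk}, a walk started in $O$ avoids $Q$ at times $0,\dots,n$ with probability at least $C^{-1}e^{-\kappa\tau n}$.

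Fix a large $n$. A \emph{cycle} is a piece of the walk which starts in $Q$, is in $O$ after $n_0$ steps, then avoids $Q$ for at least $n$ steps, and ends at its next visit to $Q$, at most $n_1$ steps later. By \eqref{eq:mix}, we can choose $n_0$ independent of $n$, and then $n_1$ depending on $n$, so that a walk started anywhere in $Q$ begins with a cycle with probability at least $c_0e^{-\kappa\tau n}$. Here $c_0>0$ does not depend on $n$.

Fix $x\in Q$. By the strong Markov property, the walk begins with $m$ consecutive cycles with probability at least $c_0^me^{-\kappa N}$, where $N=mn\tau$. In this event its first $mn$ points lie in a compact set that is independent of $m$, and at most $mn_0$ of them lie in $Q$. By \eqref{eq:walk} and \eqref{eq:walkht}, there are a compact set $Q'$ independent of $m$, and a set $Z\subset B_2$ with $m_U(Z)\ge c_0^me^{-\kappa N}$, such that for $u\in Z$,
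\[
a_lux\in Q'\quad(0\le l<N),\qquad J_{M,N}(ux)\ge(1-n_0/n)N .
\]

Choose $r,r'>0$ such that $d_X(uy,y)\ge r'$ whenever $y\in Q'$ and $r\le d(u,1)\le e^{\gamma_+}r$. Losing a constant factor in measure, we may assume that $Z$ has diameter less than $r$. Take a maximal subset $Z'\subset Z$ whose distinct elements $u,u'$ satisfy $d(a_{N-1}u'u^{-1}a_{1-N},1)\ge r$. Then $|Z'|\gg e^{hN}m_U(Z)$.

For distinct $u,u'\in Z'$, let $l$ be the first time at which $d(a_lu'u^{-1}a_{-l},1)\ge r$. This distance is then at most $e^{\gamma_+}r$. So $Z'x$ is $r'$-separated for $d_N$.

Let $m\to\infty$ and apply Lemma~\ref{lem:entropy}(ii). Since $X_{\ge M}$ is closed, we obtain an invariant probability measure $\mu$ with
\[
h_\mu(T)\ge h-\kappa+\frac{\log c_0}{n\tau},\qquad\mu(X_{\ge M})\ge1-\frac{n_0}{n}.
\]
For large $n$, this measure has the required properties.
\end{proof}

\begin{thebibliography}{99}
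\bibitem{DFSU} T.~Das, L.~Fishman, D.~Simmons and M.~Urba\'nski, \emph{A variational principle in the parametric geometry of numbers}, Adv. Math. 437 (2024), 109435.
\bibitem{DK} J.-P.~Demailly and J.~Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).
\bibitem{EK} M.~Einsiedler and S.~Kadyrov, \emph{Entropy and escape of mass for $\SL_3(\Z)\backslash\SL_3(\R)$}, Israel J. Math. 190 (2012).
\bibitem{EKP} M.~Einsiedler, S.~Kadyrov and A.~Pohl, \emph{Escape of mass and entropy for diagonal flows in real rank one situations}, Israel J. Math. 210 (2015).
\bibitem{ELMV} M.~Einsiedler, E.~Lindenstrauss, P.~Michel and A.~Venkatesh, \emph{The distribution of closed geodesics on the modular surface, and Duke's theorem}, Enseign. Math. 58 (2012).
\bibitem{EMM} A.~Eskin, G.~Margulis and S.~Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).
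\bibitem{GLM} T.~Gelander, A.~Levit and G.~Margulis, \emph{Effective discreteness radius of stabilisers for stationary actions}, arXiv:2103.11875.
\bibitem{Gr} D.~Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. 59 (1984).
\bibitem{GS} L.~Guan and R.~Shi, \emph{Hausdorff dimension of divergent trajectories on homogeneous spaces}, Compos. Math. 156 (2020).
\bibitem{Ka} S.~Kadyrov, \emph{Positive entropy invariant measures on the space of lattices with escape of mass}, Ergodic Theory Dynam. Systems 32 (2012).
\bibitem{KKLM} S.~Kadyrov, D.~Kleinbock, E.~Lindenstrauss and G.~Margulis, \emph{Singular systems of linear forms and non-escape of mass in the space of lattices}, J. Anal. Math. 133 (2017).
\bibitem{Kat} A.~Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).
\bibitem{Kh} O.~Khalil, \emph{Bounded and divergent trajectories and expanding curves on homogeneous spaces}, Trans. Amer. Math. Soc. 373 (2020).
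\bibitem{KM} D.~Kleinbock and G.~Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2, 171 (1996).
\bibitem{MV} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).
\bibitem{Mi} S.~Mirzadeh, \emph{Dimension spectra of weighted singularity and escape of mass}, arXiv:2612.00721.
\bibitem{Mo1} R.~Mor, \emph{Bounding entropy for one-parameter diagonal flows on $\SL_d(\R)/\SL_d(\Z)$ using linear functionals}, arXiv:2302.07122.
\bibitem{Mo2} R.~Mor, \emph{Upper bounds for the entropy in the cusp for one-parameter diagonal flows on $\SL_d(\R)/\SL_d(\Z)$}, arXiv:2309.01665.
\bibitem{Ra} M.~S.~Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.
\bibitem{RV} F.~Riquelme and A.~Velozo, \emph{Escape of mass and entropy for geodesic flows}, arXiv:1610.04683.
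\bibitem{Wa} P.~Walters, \emph{An introduction to ergodic theory}, Springer, 1982.
\end{thebibliography}

\end{document}
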